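\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\bS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\Oh}{\mathcal O_\hbar}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\out}{\mathrm{out}}
\newcommand{\vac}{|0\rangle}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\bmu}{{\boldsymbol\mu}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\RH}{RH}
\DeclareMathOperator{\gr}{gr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
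\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\title[The Kohno--Drinfeld theorem for wild curves]{Endomorphisms of
coinvariants\\ and the Kohno--Drinfeld theorem for wild curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\nabla$ be a $G$-connection on a smooth affine curve, with arbitrary
singularities at the punctures. We complete at $\nabla$ the Kac--Moody
module that defines the functor of coinvariants, the inverse level being a
formal variable. We identify its ring of endomorphisms with a completed
skein algebra of the quantum group, which quantizes the wild character
variety.

This quantum Riemann--Hilbert correspondence computes the monodromy of
quantum isomonodromic deformation. It gives a Kohno--Drinfeld theorem for
all wild mapping class groups: the genus, the number of poles and the
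irregular types, ramified or not, are arbitrary.
\end{abstract}

\maketitle

\section{Introduction}
Let $\fg$ be a simple Lie algebra and $X^\circ$ a punctured compact Riemann
surface. The coinvariants of modules over the affine algebra $\hat\fg$ with
respect to $\fg\otimes\Fun(X^\circ)$ carry the KZB connection, which
quantizes isomonodromic deformation~\cite{Re,BF}. At an irregular
singularity one can also deform the irregular type. Fedorov~\cite{Fe}
quantized these directions, for a regular semisimple leading term, by means
of endomorphisms of localized induced modules. For a pole of order two he
obtained the Casimir connection.

The basic problem about these connections is to find their monodromy. For
simple poles in genus zero it is given by $R$-matrices, by the theorem of
Kohno and Drinfeld~\cite{Ko,Dr}. For the Casimir connection it is given by
the quantum Weyl group, by the theorem of Toledano Laredo~\cite{TL}. In the
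classical limit the answer is known in general: wild mapping class groups
act on wild character varieties~\cite{Bo1,Bo2,BY,DRY}. We shall prove the
quantum statement in the same generality.

To do so we exchange the roles of the two subalgebras in Fedorov's
construction. We induce from the \emph{global} subalgebra
$\fg\otimes\Fun(X^\circ)$, and complete the resulting module at a connection
$\nabla$. Its endomorphisms act on the coinvariants of every smooth module
$M$ and commute with $\End(M)$, so they are conserved quantities for
Fedorov's hamiltonians. No normal form of $\nabla$ enters this definition.

Theorem~\ref{ThRH} calculates this ring of endomorphisms in terms of the
quantum group $U_q\fg$. Theorem~\ref{ThMon} says that the answer is
horizontal when the curve and the irregular types vary. Thus the monodromy
is obtained by moving ribbon graphs on a surface.

\subsection{Recessive sections}
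Insert finite-dimensional representations at auxiliary points of $X^\circ$.
Moving and fusing these points, one attaches an operator on coinvariants to
a ribbon graph. To see Stokes data we let some of the points run into the
punctures, and keep only the flat sections of fastest decay. After
completion, the differential equations are iterated extensions of the
classical ones. Hence all the necessary analysis reduces to a Poincar\'e
lemma with growth conditions, which is insensitive to ramification and to
degenerate leading terms.

\subsection{Relation to quantum Stokes matrices}
The closest results are those of Toledano Laredo and Xu~\cite{TX} and of
Xu~\cite{Xu}. The former obtain $U_q\fg$ from the Stokes data of a pole of
order two. The latter treats $\mathfrak{gl}_n$ on $\mathbb P^1$ with one
simple pole and one pole of any order with regular semisimple leading term.
It constructs an algebra homomorphism quantizing the Riemann--Hilbert map
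near the trivial Stokes data, and asks how quantum Stokes matrices vary with
the irregular type. Adic completion and KZ systems with auxiliary points are
used there too. Irregular KZ connections in genus zero are constructed
in~\cite{FR,CFRW,Su}.

\subsection{Relation to skein theory}
Operators attached to loops go back to Verlinde~\cite{Ve}. Lines ending at
irregular singularities appear, at a physical level of rigor, in Liouville
theory~\cite{Ga}. Describing Stokes data by subdominant solutions is an idea
of Sibuya; for the language of flags see~\cite{FG,BBMY}. Moduli of local
systems with flags are quantized in~\cite{GS,JLSS}. Our skein algebra
follows the same pattern, with additional incidence relations.

\subsection{Scope}
Our results are formal in the inverse level $\hbar$, as are those
of~\cite{Dr,TL}. They describe the monodromy of the algebra of operators on
coinvariants. We make no claim about convergence in $\hbar$.

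\section{Main results}
\subsection{Notation}
Let $G$ be a simply connected simple complex group, $\fg$ its Lie algebra,
$\fh$ a Cartan subalgebra, and $h^\vee$ the dual Coxeter number. We
normalize the invariant form so that long roots have square length $2$.
Denote by $C$ the Casimir element and by $\Omega\in\fg\otimes\fg$ the
Casimir tensor. Let $V_\lambda$ be the irreducible representation with
\emph{extremal} weight $\lambda$, and $v_\lambda$ a vector of this weight.

Let $X$ be a compact Riemann surface, $D$ a non-empty finite subset, and
$X^\circ=X\setminus D$. Choose a coordinate $t$ at each puncture. Set
\[
 L\fg=\bigoplus_D\fg((t)),\qquad \fg_N=\bigoplus_Dt^N\fg[[t]],\qquad
 \fg_\out=\fg\otimes\Fun(X^\circ)\subset L\fg .
\]
We write $\Res$ for the sum of residues over $D$. All $G$-bundles on
$X^\circ$ are trivial, so an algebraic connection has the form $\nabla=d+A$
with $A\in\fg\otimes\Omega^1(X^\circ)$.

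\subsection{The completed module}
Let $U$ be the $\C[\hbar]$-algebra generated by symbols $\tilde x$, linear
in $x\in L\fg$, with relations
\begin{equation}\label{rel}
 [\tilde x,\tilde x']=\hbar\bigl(\widetilde{[x,x']}+
 (1-h^\vee\hbar)\Res(dx,x')\bigr).
\end{equation}
Setting $\tilde x=\hbar x$, we recognize the relations of $\hat\fg$ at the
level $k$ with $\hbar=1/(k+h^\vee)$.

Fix $\nabla=d+A$ and put $y_x=\tilde x-\Res(A,x)$. Give $y_x$ weight $1$ and
$\hbar$ weight $2$. Let $\fm_n$ be the ideal spanned by the products of
weight at least $n$. For $N\ge1$ not less than the pole orders of $A$, set
\[
 \FF_{N,n}=U/(\tilde\fg_\out U+U\tilde\fg_N+\fm_n),\qquad
 \FF_\nabla=\varprojlim_{N,n}\FF_{N,n}.
\]
This is a right $U$-module, topologically generated by the image $\vac$ of
$1$. It has no $\hbar$-torsion, and $\FF_\nabla/\hbar\FF_\nabla$ is the ring
of formal functions at $\nabla$ on the space of all connections
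(see~\S\ref{KZB}). We denote by $\End_U(\FF_\nabla)$ the ring of its
continuous endomorphisms.

A gauge transformation $g\in G(X^\circ)$ acts on $U$ by
\[
 \tilde x\mapsto\widetilde{\Ad_gx}+(1-h^\vee\hbar)\Res(g^{-1}dg,x).
\]
Hence $\Aut(\nabla)$ acts on $\FF_\nabla$ and on $\End_U(\FF_\nabla)$.

\subsection{The functor of coinvariants}\label{COINV}
Let $M$ be a smooth $U$-module, that is, each vector is killed by some
$\tilde\fg_N$. Set
\[
 \cF(M)=\varprojlim_n M/(\tilde\fg_\out M+\fm_nM).
\]
An element $W\in\End_U(\FF_\nabla)$ acts on $\cF(M)$ by
$m\mapsto(W\vac)m$. This is well defined because
$(W\vac)\tilde\fg_\out=0$. The action is functorial in $M$, so it commutes
with $\End_U(M)$.

\subsection{Recollection on Stokes data}\label{STOKES}
Near a puncture we work on the universal cover of the punctured disc. The
connection $\nabla$ has an \emph{irregular type}
\[
 Q=\sum_pQ_pt^{-p},\qquad Q_p\in\fh,\qquad Q(e^{2\pi i}t)=wQ(t).
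\]
Here the sum is over finitely many $p\in\frac1m\mathbb Z_{>0}$, and $w$ is in
the Weyl group. Every direction has a sectorial neighborhood on which
$\nabla$ has a $G$-valued flat section
\begin{equation}\label{HT}
 H(t)e^{-Q(t)},\qquad H\text{ holomorphic of polynomial growth};
\end{equation}
see~\cite{BV,Bo2,BY}. Let $L\subset G$ be the centralizer of $Q$.

An \emph{arc} is a germ $t=se^{i\theta(s)}$, $s\to0^+$, with $\theta$ real
analytic in $s^{1/m}$. A root $\alpha$ is \emph{positive} (resp.\
\emph{negative}) on an arc if $\re\alpha(Q)$ tends to $+\infty$ (resp.\
$-\infty$) along it. If $\alpha(Q)$ has a pole of order $p>0$, then near any
direction
\begin{equation}\label{factor}
 \re\alpha(Q)=s^{-p}u\qquad\text{or}\qquad
 \re\alpha(Q)=s^{-p}u\cdot(\theta-\theta_\alpha(s)),
\end{equation}
where $u$ is a non-vanishing analytic function of $(s^{1/m},\theta)$. The
arcs $\theta_\alpha$ are the \emph{Stokes curves} of $\alpha$, and their
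tangents are the \emph{Stokes directions}.

An arc $a$ is \emph{regular} if every root with $\alpha(Q)\ne0$ is positive
or negative on it. The positive roots then define a parabolic subgroup $P_a$
with Levi factor $L$. Let $\Lambda_a$ be its monoid of dominant characters.
The section~\eqref{HT} defines a flat reduction of $\nabla$ to $P_a$, which
we call the \emph{flag} at $a$. It is determined by the lines spanned by
$He^{-Q}v_\lambda$, $\lambda\in\Lambda_a$. These are the lines of fastest
decay along $a$.

A \emph{system of arcs} is a finite non-empty set of regular arcs at each
puncture with $Q\ne0$, such that no root has two Stokes curves between
consecutive arcs. Let $\Sigma$ be $X$ with small discs around $D$ removed.
Let
\[
 Y=\Hom(\pi_1\Sigma,G)\times\prod_aG/P_a
\]
be the variety of framed local systems with a flag at each arc. For
consecutive arcs $a,a'$ let $O_{aa'}$ be the $G$-orbit of the base point of
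$G/P_a\times G/P_{a'}$. Define $Z\subset Y$ by requiring consecutive flags,
compared along the boundary of $\Sigma$, to lie in $O_{aa'}$. Define the
closed subscheme $\bar Z\subset Y$ in the same way using the closures
$\bar O_{aa'}$.

The Riemann--Hilbert correspondence $\nabla\mapsto\xi(\nabla)$ is an
equivalence between the groupoid of connections with the given irregular
types and the groupoid $Z/G$; see~\cite{BY}, \cite[\S2]{HS}, and
compare~\cite{BBMY}. The affine quotient $Z/\!/G$ is the \emph{wild character
variety}.

A deformation of $(X,D,Q)$ is \emph{admissible} if $w$ and the pole orders
of all $\alpha(Q)$ stay constant. We say that $Q$ is \emph{in general
position} if, on every Stokes curve of a root $\alpha$, each root $\beta$
with $\beta(Q)\notin\R\alpha(Q)$ is positive or negative.

\begin{lemma}\label{LmArcs}
{\rm(a)} $Z$ does not depend on the system of arcs.

{\rm(b)} The types in general position are dense among the admissible
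deformations of any $Q$.

{\rm(c)} For $Q$ in general position there is a regular arc between any two
consecutive Stokes curves. The parabolics on the two sides of a Stokes curve
lie in a parabolic $\tilde P$ and have opposite images in its Levi quotient.
\end{lemma}

We shall use two kinds of systems. A \emph{coarse} system has one ray
between any two consecutive Stokes directions. A \emph{fine} system, defined
for $Q$ in general position, has one arc between any two consecutive Stokes
curves. A coarse system for $Q_0$ remains a system of arcs for nearby
admissible $Q$. If $Q$ is in general position, it is part of a fine system.

\subsection{The quantum wild character variety}
Let $\cC$ be the ribbon category of $U_q\fg$-modules that are free of finite
rank over $\C[[\hbar]]$, where $q=e^{-\pi i\hbar}$. The objects of the skein
category $\Sk(\Sigma)$ are configurations of framed points labelled by
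objects of $\cC$. Its morphisms are linear combinations of ribbon graphs in
$\Sigma\times[0,1]$ modulo the local relations of $\cC$; see~\cite{Co}. We
call them \emph{webs}.

Fix a system of arcs. Let $x_a$ be the point where $a$ enters $\Sigma$,
framed along $a$. For $\bl\in\prod_a\Lambda_a$ put
\[
 S_\bl=\Hom_{\Sk(\Sigma)}\Bigl(\bigsqcup_a(x_a,V_{\lambda_a}),\
 \varnothing\Bigr),\qquad S=\bigoplus_\bl S_\bl .
\]
The Cartan embeddings $V_{\lambda+\mu}\to V_\lambda\otimes V_\mu$ in $\cC$,
normalized on highest vectors, are coassociative. They make $S$ an algebra.
Namely, to define $\Gamma'\Gamma$ for $\Gamma\in S_\bl$ and
$\Gamma'\in S_\bmu$, split each $V_{\lambda_a+\mu_a}$ into two points on $a$,
with $V_{\mu_a}$ nearer to the puncture. Apply $\Gamma$ to the points
$V_{\lambda_a}$, and then apply $\Gamma'$ to the remaining points.

At $\hbar=0$ webs are invariant functions of holonomies
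(see~\cite{BBJ,GJS}). Together with the Borel--Weil theorem this gives
\begin{equation}\label{classical}
 S_\bl/\hbar S_\bl=\Bigl(\Fun\bigl(\Hom(\pi_1\Sigma,G)\bigr)\otimes
 \bigotimes_aV_{\lambda_a}^*\Bigr)^G=H^0(Y,\cL_\bl)^G ,
\end{equation}
where $\cL_\bl=\boxtimes_a\cL(\lambda_a)$, and $\cL(\lambda)$ is the
homogeneous line bundle with sections $V_\lambda^*$. The product becomes the
product of sections.

\begin{lemma}\label{LmAmple}
For a coarse or a fine system there is $f\in S_{\mathbf d}$, with
$\cL_{\mathbf d}$ ample, such that $Z$ is the non-vanishing locus of
$f\bmod\hbar$ in $\bar Z$.
\end{lemma}

Since $S/\hbar S$ is commutative, the powers of $f$ satisfy the Ore
conditions in $S/\hbar^jS$. For a coarse system we set
\[
 \bS=\varprojlim_j\,(S/\hbar^jS)[f^{-1}]_0,
\]
where the subscript denotes the part of degree zero.

For a fine system we first impose relations. Let $a,a'$ be consecutive arcs
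and $\lambda\in\Lambda_a\cap\Lambda_{a'}$. An \emph{incidence web} begins by
splitting off a copy of $V_\lambda$ at $x_a$ and a copy at $x_{a'}$. It
brings them together along the boundary, applies a morphism
$V_\lambda\otimes V_\lambda\to V$ that kills $V_{2\lambda}$, and then
continues arbitrarily. Let $I\subset S$ be the ideal generated by the
incidence webs. The \emph{quantum wild character variety} is the algebra
\[
 \Oh=\varprojlim_j\,\bigl(S/(I+\hbar^jS)\bigr)[f^{-1}]_0 .
\]
It does not depend on $f$. If the fine system contains a coarse system for a
nearby type $Q_0$, then putting trivial labels on the new arcs gives a
surjection $\bS\to\Oh$ (see~\S\ref{PRELIM}).

\begin{proposition}\label{PrBetti}
{\rm(a)} $\Oh$ is a flat deformation of $\Fun(Z/\!/G)$.

{\rm(b)} The algebras $\Oh$ extend uniquely to a local system over all
admissible deformations of $(X,D,Q)$ in which the elements of the algebras
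$\bS$ give locally constant sections.
\end{proposition}

Thus the kernel of $\bS\to\Oh$ is the same for all $Q$ in general position
near $Q_0$, and the quotient by this kernel is $\Oh$ for the type $Q_0$. The
monodromy of this local system is an action of the \emph{wild mapping class
group}, the fundamental group of the moduli of admissible deformations. It
is defined in terms of $U_q\fg$ alone. One carries webs along with the
marked surface, and before Stokes curves cross one rewrites them as
fractions of webs ending on the rays of a coarse system.

\subsection{The quantum Riemann--Hilbert correspondence}
For $\xi\in Z$ let $\widehat{\mathcal O}_{\hbar,\xi}$ be the completion of
$\Oh$ at the kernel of the character $\Oh\to\Fun(Z)^G\to\C$ given by $\xi$.

\begin{theorem}\label{ThRH}
Let $\nabla$ be any $G$-connection on $X^\circ$, and $\xi=\xi(\nabla)$.

{\rm(a)} There is a natural homomorphism of $\C[[\hbar]]$-algebras
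\[
 \RH_\nabla:\Oh\to\End_U(\FF_\nabla).
\]
Modulo $\hbar$, the vector $\RH_\nabla(\varphi)\vac$ is the pullback of
$\varphi$ under the Riemann--Hilbert map.

{\rm(b)} If the orbit of $\xi$ in $Z$ is closed, then $\RH_\nabla$ induces
an isomorphism
\[
 \widehat{\mathcal O}_{\hbar,\xi}\ \xrightarrow{\ \sim\ }\
 \End_U(\FF_\nabla)^{\Aut(\nabla)} .
\]
\end{theorem}

\begin{remarks}
1. Part (b) covers every point of $Z/\!/G$. If $\Aut(\nabla)$ is the center
of $G$, the right-hand side is the whole ring of endomorphisms.

2. The Riemann--Hilbert map is defined on \emph{all} infinitesimal
deformations of $\nabla$, including those that raise the orders of the
poles; see Lemma~\ref{LmClassical}.
\end{remarks}

\subsection{Monodromy}
Consider a holomorphic family of connections $\nabla_b=d+A_b$ on curves
$X_b^\circ$, with bounded pole orders, where $b$ runs over a manifold $B$.
We call it \emph{admissible} if $(X_b,D_b,Q_b)$ is an admissible deformation
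and, locally on $B$, the factors $H$ in~\eqref{HT} can be chosen holomorphic
in $b$ with uniform bounds. It is \emph{isomonodromic} if, moreover,
$\xi(\nabla_b)$ is locally constant.

We shall use the classical fact that, locally over any admissible
deformation of $(X,D,Q)$, there is an isomonodromic family with any given
$\xi$. One glues the sectorial models by constant Stokes factors, applies
the Malgrange--Sibuya theorem with parameters (see~\cite{BV,Bo1}), and
trivializes the resulting bundle on $X_b^\circ$ by~\cite{DS}.

Locally on $B$, a vector field $\partial$ lifts to a vector field
$\tilde\partial$ on the family of curves with poles only along $D$. It acts
on Laurent series, hence by a derivation on the family of algebras $U$, and
it preserves $\fg_\out$. So it defines operators
\[
 \tilde\partial:\FF_{N',n+1}\to\FF_{N,n},\qquad N'\gg N,
\]
between vector bundles on $B$, satisfying the Leibniz rule. A holomorphic
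family $W_b\in\End_U(\FF_{\nabla_b})$ is \emph{horizontal} if it commutes
with all $\tilde\partial$.

\begin{theorem}\label{ThMon}
{\rm(a)} For an admissible family and a locally constant section $\varphi$
of $\Oh$, the family $\RH_{\nabla_b}(\varphi)$ is holomorphic and
horizontal.

{\rm(b)} Suppose the family is isomonodromic and the orbit of $\xi$ is
closed. Then every element of $\End_U(\FF_{\nabla_b})^{\Aut(\nabla_b)}$ has a
unique horizontal continuation along any path in $B$. Under
Theorem~\ref{ThRH} this continuation is the parallel transport in the local
system $\Oh$. In particular, if the path covers an element $\gamma$ of the
wild mapping class group, the continuation is the isomorphism
$\widehat{\mathcal O}_{\hbar,\xi}\to\widehat{\mathcal O}_{\hbar,\gamma\xi}$
given by the action of $\gamma$ on webs.
\end{theorem}

\begin{remarks}
1. Write $\tilde\partial=\partial+v(t)\partial_t$ near $D$. The KZB operator
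on coinvariants is $\partial+T_v$, where $T_v$ is the Sugawara operator with
$[T_v,x]=v\partial_tx$ (one multiplies by $\hbar$ to clear the denominator).
Its commutator with the action of $W$ is the action of
$\tilde\partial(W\vac)$. Thus horizontal families solve the KZB equations in
Heisenberg form.

2. In the irregular directions the hamiltonians of~\cite{Fe} come from
endomorphisms of $M$, so they commute with $\RH_\nabla(\varphi)$
by~\S\ref{COINV}. For a fixed curve, horizontality says that the series
$\RH_{\nabla_b}(\varphi)\vac$ are re-expansions of one another. So part~(b)
describes the analytic continuation of the conserved quantities. The Casimir
connection corresponds to $X^\circ=\C^\times$ with $Q=Q_1/t$ at zero, where
$Q_1$ is regular, and $Q=0$ at infinity.
\end{remarks}

\subsection{The first Painlev\'e equation}
Let $G=SL_2$, $X^\circ=\C$, and let $Q$ have a pole of order $5/2$. There are
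five Stokes directions, and $Z$ consists of five cyclically ordered points
of $\mathbb P^1$ with distinct neighbors. Here $I=0$, $S$ is the skein algebra
of a pentagon, and $f$ can be taken to be the product of its sides. Rotating
$Q$ to $-Q$ gives a loop in the moduli of irregular types. By
Theorem~\ref{ThMon} its quantum monodromy rotates the pentagon by one step.

\section{Proofs of main results}
\subsection{Finite dimensional preliminaries}\label{PRELIM}
\begin{proof}[Proof of Lemma~\ref{LmArcs}]
(a) It is enough to insert an arc $a'$ between consecutive arcs $a,a''$. No
root changes sign twice, so $P_a\cap P_{a''}\subset P_{a'}$ and
$P_{a'}=(P_a\cap P_{a'})(P_{a'}\cap P_{a''})$. Hence
\begin{equation}\label{bruhat}
 O_{aa'}\times_{G/P_{a'}}O_{a'a''}=G/(P_a\cap P_{a''})=O_{aa''}.
\end{equation}

(b) The admissible deformations form an open subset of a complex vector
space $\bigoplus_pE_p$, where $Q_p\in E_p\subset\fh$. Let $\alpha(Q)$ and
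$\beta(Q)$ be non-zero. Suppose their pole orders differ, or the ratio of
their leading coefficients is not a real constant on this space. Then on an
open dense subset they have no common Stokes direction. Otherwise let $c$ be
this constant and put $\gamma=\beta-c\alpha$. On the Stokes curves of
$\alpha$ we have $\re\beta(Q)=\re\gamma(Q)$. Either $\gamma(Q)$ vanishes
identically, or it has a smaller pole order than $\alpha(Q)$. In the second
case the real part of its leading term is generically non-zero in the Stokes
directions of $\alpha$.

(c) The mean of two consecutive Stokes curves is regular by~\eqref{factor}.
Let $\tilde P$ be the parabolic defined by $\re Q$ at a point of a Stokes
curve of $\alpha$. The roots of its Levi factor are those with
$\beta(Q)\in\R\alpha(Q)$. Those with $\beta(Q)\ne0$ change sign across the
curve, and no other root does.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LmAmple}]
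\emph{Step 1.} Let $a,a'$ be consecutive arcs. Let $\chi$ be a character of
$L$ with $\langle\chi,\alpha^\vee\rangle>0$ for all roots that are negative
on $a$ and positive on $a'$. We claim that $\cL(-\chi)\boxtimes\cL(\chi)$ has
an invariant section on $\bar O_{aa'}$ with non-vanishing locus $O_{aa'}$.

Suppose first that the two parabolics are as in Lemma~\ref{LmArcs}(c). Then
$\bar O_{aa'}$ is the fiber product of $G/P_a$ and $G/P_{a'}$ over
$G/\tilde P$. The section is the pairing between the representation of the
Levi quotient of $\tilde P$ with extremal weight $\chi$ and its dual.

In general, join $P_a$ to $P_{a'}$ by a minimal gallery of parabolics with
Levi factor $L$. Its steps are of the kind just considered. The variety of
chains of flags, with each step in the orbit closure, is irreducible and
proper over $\bar O_{aa'}$. By~\eqref{bruhat} its open orbit maps
isomorphically onto $O_{aa'}$, so it is the full preimage of $O_{aa'}$. The
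product of the sections for all the steps descends to $\bar O_{aa'}$, since
Schubert varieties are normal.

\emph{Step 2.} Fix a small radius $s$. Identify $\fh$ with $\fh^*$, take real
parts with respect to the span of the roots, and put
\[
 \chi(\theta)=\re\sum_p\frac{Q_p\,(se^{i\theta})^{-p}}{ip},
 \qquad\text{so that}\qquad \chi'(\theta)=-\re Q(se^{i\theta}).
\]
Let $\dots<\theta_j<\theta_{j+1}<\dots$ be the Stokes directions in the coarse
case, and the arguments of the Stokes curves at radius $s$ in the fine case.
Set $\chi_j=\chi(\theta_j)$. Looking at leading terms, we see that $\chi_j$
satisfies the inequalities of Step~1 at the $j$-th crossing. Also,
\[
 \chi_j-\chi_{j+1}=\int_{\theta_j}^{\theta_{j+1}}\re Q(se^{i\theta})\,d\theta
\]
is strictly dominant for the arc between the two crossings. All these
conditions are open. So we may replace the $\chi_j$ by integral characters,
keeping the property that a full turn acts on them by $w$.

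The product of the sections of Step~1 over a full turn at each puncture is
now an invariant section of an ample line bundle on $\bar Z$, with
non-vanishing locus $Z$. A power of it extends to $Y$. The extension can be
chosen invariant because $G$ is reductive, and it lifts to $S$
by~\eqref{classical}.
\end{proof}

Thus $Z$ is closed in the affine variety $Y_f$. Let the system be fine.
By~\eqref{classical} and reductivity, $I$ reduces modulo $\hbar$ to the
invariants in the ideal of the equations
\[
 v\otimes v'\in V_{2\lambda},\qquad\lambda\in\Lambda_a\cap\Lambda_{a'},
\]
where $v,v'\in V_\lambda$ span the lines of two consecutive flags. These
equations hold on $\bar O_{aa'}$. They include $v\wedge v'=0$, which defines
$\bar O_{aa'}$ as a scheme when $\lambda$ is strictly dominant for
$\tilde P$. Therefore
\[
 \bigl(S/(I+\hbar S)\bigr)[f^{-1}]=\bigoplus_\bl H^0(Z,\cL_\bl)^G,
 \qquad \Oh/\hbar\Oh=\Fun(Z)^G,
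\]
where the sum is over all characters. Every homogeneous element of $S$ that
does not vanish on $Z$ is thus invertible in this localization, hence also
modulo any $\hbar^j$. This shows that $\Oh$ does not depend on $f$, and it
defines the map $\bS\to\Oh$. The latter is surjective modulo $\hbar$, since
$Z$ is closed in $Y_f$ for the coarse system. So it is surjective.

\subsection{The classical correspondence}
\begin{lemma}\label{LmClassical}
The flags of fastest decay define a map from the infinitesimal deformations
of $\nabla$ to those of $\xi$ in $Z/G$. If the orbit of $\xi$ is closed, this
map identifies the completed local ring of $Z/\!/G$ with the ring of formal
functions at $\nabla$ invariant under $\fg_\out$ and $\Aut(\nabla)$.
\end{lemma}
\begin{proof}
Let $\tilde X$ be the real oriented blow-up of $X$ at $D$. Let $\mathcal E$
be the sheaf on $\tilde X$ of flat sections of the adjoint connection with
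polynomial growth. The de Rham complex with polynomial growth is a
resolution of $\mathcal E$, and its hypercohomology is the algebraic de Rham
cohomology of $X^\circ$; see~\cite[Ch.~IV]{Ma} and~\cite{Sa}. Thus the dg Lie
algebra $(\fg\otimes\Omega^\bullet(X^\circ),\nabla)$ is quasi-isomorphic to
$R\Gamma(\tilde X,\mathcal E)$.

Consequently, over an Artinian local ring with maximal ideal $\mathfrak n$,
the groupoid of deformations of $\nabla$ is equivalent to that of torsors
under $\exp(\mathcal E\otimes\mathfrak n)$. A deformation goes to the sheaf
of its trivializations of polynomial growth.

By~\eqref{HT}, the stalk of $\mathcal E$ is $\fg$ in the interior. It is the
Lie algebra of $P_a$ between two Stokes directions, and that of
$P_a\cap P_{a'}$ at a Stokes direction. So a torsor is a deformation of the
local system and of its flags that keeps consecutive flags in $O_{aa'}$.
This is a deformation of $\xi$ in $Z/G$.

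The equivalence respects the action of $\Aut(\nabla)$, which is the
stabilizer of $\xi$. So the ring in question is the ring of formal functions
on $Z$ at $\xi$ invariant under $\fg$ and the stabilizer. By Luna's slice
theorem this is the completed local ring of $Z/\!/G$.
\end{proof}

\subsection{Coinvariants with insertions}\label{KZB}
Let $V_1,\dots,V_l$ be finite-dimensional representations of $\fg$, and let
$\mathbf V$ be their tensor product. Let $\FF_{N,n}(\mathbf V)$ be the
quotient of
\[
 \mathcal O_{(X^\circ)^l}\otimes\mathbf V\otimes U/(U\tilde\fg_N+\fm_n)
\]
by the images of the operators $\tilde x+\hbar\sum_ix(z_i)^{(i)}$,
$x\in\fg_\out$.

Write $L\fg=\fg_\out\oplus\mathfrak c\oplus\fg_N$. By Serre duality
$\mathfrak c$ is dual to $\fg\otimes H^0(X,\Omega^1(ND))$. Use the PBW basis
of $U$ in the elements $y_x$, ordered according to this decomposition.
By~\eqref{rel} reordering does not lower weights, so $\fm_n$ is spanned by
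the basis monomials of weight at least $n$. For $x\in\fg_\out$ the quotient
replaces $y_x=\tilde x$ by an operator of weight $2$. Hence
$\FF_{N,n}(\mathbf V)$ is a trivial vector bundle. Its fiber is $\mathbf V$
tensored with the span of the monomials of weight less than $n$ in $\hbar$
and $y_x$, $x\in\mathfrak c$. This also proves the assertions about
$\FF_\nabla$ made after its definition. We measure growth in this
trivialization, and we filter the bundle by weight.

Since $X^\circ\times X^\circ$ is affine, there is an algebraic kernel
$r(z,z')\,dz$, regular off the diagonal, with
\[
 r(z,z')=\frac1{z-z'}+r_0(z)+O(z-z')
\]
in a local coordinate. Let $J$ run over an orthonormal basis of $\fg$, and
put
\begin{equation}\label{kzb}
 \nabla_i=\partial_{z_i}+\sum_JJ^{(i)}\otimes\widetilde{J\,r(z_i,\cdot)}
 +\hbar\sum_{j\ne i}r(z_i,z_j)\,\Omega^{(ij)}+\hbar\,r_0(z_i)\,C^{(i)} .
\end{equation}
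For points framed by tangent vectors $\zeta_i\partial_{z_i}$ we add the
terms $\frac\hbar2C^{(i)}d\log\zeta_i$.

\begin{lemma}\label{LmKZB}
These formulae define a flat connection on $\FF_{N,n}(\mathbf V)$ over the
space of framed configurations, independent of $r$ and of the coordinates.
The associated graded connection is $\gr\FF_{N,n}$ tensored with the
connection induced by $\nabla$ on $V_1\boxtimes\dots\boxtimes V_l$. Right
multiplications by elements of $U$ and gauge transformations give horizontal
maps $\FF_{N',n}(\mathbf V)\to\FF_{N,n}(\mathbf V)$ for $N'\gg N$.
\end{lemma}
\begin{proof}
This is the usual construction of the KZ connection, cf.~\cite{FB}. Before
dividing by $\fm_n$ the coinvariants are free over $\C[\hbar]$, so we may
invert $\hbar$. They are then the coinvariants of the tensor product of
$U/U\tilde\fg_N$ and the Weyl modules induced from the $V_i$, with respect to
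the $\fg$-valued functions on $X^\circ\setminus\{z_i\}$.

The Sugawara operator $L_{-1}$ acts on loops as minus the derivative. So the
commuting operators $\partial_{z_i}+L_{-1}^{(i)}$ descend to the
coinvariants. They commute with gauge transformations and with right
multiplications. The vectors of $V_i$ are primary of weight $\hbar C/2$,
which gives the dependence on the coordinate. On these vectors
$L_{-1}=\hbar\sum_JJ_{-1}J_0$. Eliminating $J_{-1}$ by means of the function
$J\,r(z_i,\cdot)$, we obtain~\eqref{kzb}.

Finally, $\tilde x$ acts on the associated graded space by $\Res(A,x)$, and
$\Res(A,J\,r(z,\cdot))=(A(z),J)$ by the residue theorem.
\end{proof}

\begin{proposition}\label{PrSkein}
The spaces of germs of flat sections of the bundles $\FF_{N,n}(\mathbf V)$
form a $\C[[\hbar]]$-linear functor on $\Sk(X^\circ)$.
\end{proposition}
\begin{proof}
By Drinfeld's theorem~\cite{Dr} we may replace $\cC$ by the equivalent ribbon
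category of $\fg$-modules defined by the connection
$d+\hbar\sum_{i<j}\Omega^{(ij)}d\log(z_i-z_j)$. By~\cite[Theorem~2.28]{Co}
the skein category is the factorization homology of $\cC$, that is, the
colimit of the powers of $\cC$ over disjoint unions of discs. So a functor
on it is given by local systems on the framed configuration spaces,
multilinear in the labels, with horizontal isomorphisms for inserting a
trivial label and for fusing two points. These must be compatible with the
unit, associativity, braiding and twist of $\cC$.

A trivial label does not affect~\eqref{kzb}. Along $z_1=z_2$ the connection
has a logarithmic pole with nilpotent residue $\hbar\Omega^{(12)}$. On this
diagonal $r(z_1,z_2)+r(z_2,z_1)=2r_0$. Also, $C^{(1)}+C^{(2)}+2\Omega^{(12)}$
is the Casimir operator of $V_1\otimes V_2$. So $\nabla_1+\nabla_2$ restricts
to~\eqref{kzb} for one point labelled $V_1\otimes V_2$. Therefore
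\begin{equation}\label{fusion}
 \Psi\mapsto\lim_{z_1\to z_2}
 \bigl((z_1-z_2)/\zeta\bigr)^{\hbar\Omega^{(12)}}\Psi,
\end{equation}
with the limit taken along the common framing $\zeta$, is a horizontal
isomorphism.

When several points collide, rescale their differences. The regular terms
of~\eqref{kzb} disappear, and we are left with the connection defining
$\cC$. Hence two orders of fusion differ by its associator. A half-turn of
two points gives its braiding, and a full turn of a framing gives its twist.
\end{proof}

\subsection{A Poincar\'e lemma}
Let $R\subset\R^k\times\R_{>0}^l$ be a bounded convex set, stable under the
maps $x=(c,s)\mapsto\tau x:=(c,\tau s)$ for $0<\tau\le1$. Let
$\rho:R\to(0,1]$ be concave; then $\rho(\tau x)\ge\tau\rho(x)$. A function or
a form is \emph{moderate} if it is $O(\rho^{-K})$ for some $K$. A function $g$
is \emph{growing} if, for some $\delta>0$,
\[
 \re g\ge1,\qquad\re g(\tau x)\ge\tau^{-\delta}\re g(x).
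\]

\begin{lemma}\label{LmPoincare}
Consider an integrable system
\[
 dy_j=y_j\,dg_j+\sum_{i<j}\eta_{ji}\,y_i
\]
with smooth coefficients on $R$. Assume that the forms $\eta_{ji}$ are
moderate and that each $g_j$ is zero or growing. Then the space of moderate
solutions has a basis indexed by the $j$ with $g_j=0$, in which the $j$-th
solution has $y_j=1$ and $y_i=0$ for $i<j$. A solution that grows at most
polynomially along one path $\tau x$, $\tau\to0$, is moderate.

If the system depends holomorphically on parameters, with uniform estimates,
then so does this basis.
\end{lemma}
\begin{proof}
Suppose moderate $y_1,\dots,y_{j-1}$ have been found. We must solve
$dy-y\,dg=\eta$, where $g=g_j$, the form $\eta$ is moderate, and
$e^{-g}\eta$ is closed by integrability.

If $g=0$, integrate $\eta$ along segments from a base point. The result is
moderate since $\rho$ is concave. If $g$ is growing, put
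\[
 y(x)=e^{g(x)}\int_{\{\tau x:\ 0<\tau\le1\}}e^{-g}\eta .
\]
Then
\[
 |y(x)|\le\mathrm{const}\cdot\rho(x)^{-K}
 \int_0^1\tau^{-K}e^{1-\tau^{-\delta}}d\tau ,
\]
so $y$ is moderate. It solves the equation by Stokes' formula, because
$e^{-g}\eta$ is closed and decays rapidly as $\tau\to0$.

The homogeneous solution $e^g$ is moderate if and only if $g=0$. This gives
the basis, and the integrals give the statement about parameters. Applying
the result to a single path, we find that the solutions of polynomial growth
along it form a space of the same dimension. It contains the moderate
solutions, so the two spaces coincide.
\end{proof}

\subsection{Recessive sections}
Fix any system of arcs, and take the removed discs small enough. Consider a
configuration consisting of \emph{inner points} in the interior of $\Sigma$,
with arbitrary labels, and of \emph{ends}. An end is a point $t_i$ on an arc
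$a$ inside a removed disc, framed along $a$ and labelled $V_{\lambda_i}$ with
$\lambda_i\in\Lambda_a$. An arc may carry several ends. A flat section $\Psi$
of $\FF_{N,n}(\mathbf V)$ is \emph{recessive} if
\[
 e^{\sum_i\lambda_i(Q(t_i))}\,\Psi
\]
grows at most polynomially when the ends move along their arcs, all the
radii $s_i=|t_i|$ being multiplied by $\tau\to0$.

\begin{proposition}\label{PrRec}
{\rm(a)} The associated graded space of the recessive sections is the tensor
product of $\gr\FF_{N,n}$, the lines of fastest decay at the ends, and the
fibers of $\nabla$ at the inner points. Recessive sections are preserved by
moving the ends along their arcs, and by the morphisms of $\Sk(\Sigma)$
acting on the inner points.

{\rm(b)} A recessive section remains recessive when the end of largest
radius on an arc is moved into $\Sigma$ and regarded as an inner point.

{\rm(c)} Fusion of two neighboring ends labelled $V_\lambda$, $V_\mu$
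identifies the recessive sections with the recessive sections for one end
labelled $V_{\lambda+\mu}\subset V_\lambda\otimes V_\mu$.

{\rm(d)} Let $a,a'$ be consecutive arcs and
$\lambda\in\Lambda_a\cap\Lambda_{a'}$. Recessive sections are preserved by
moving an end labelled $V_\lambda$ from one of these arcs to the other, at a
radius larger than that of all other ends on them.
\end{proposition}
\begin{proof}
\emph{Step 1.} Let $R$ be the set of radii of the ends, with their order on
each arc fixed, times small convex sets of positions of the inner points.
Let $\rho$ be the minimum of the radii and of the differences of radii on the
same arc. Distinct arcs have finite order of contact, so the distances
between the points are bounded below by a power of $\rho$. The connection is
algebraic, so its coefficients are moderate.

Substitute
\[
 \Psi=e^{-\sum_i\lambda_i(Q(t_i))}\Bigl(\bigotimes_iH(t_i)\Bigr)y,
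\]
using flat frames of $\nabla$ at the inner points. By Lemma~\ref{LmKZB} we
get a triangular system as in Lemma~\ref{LmPoincare}, with exponents
\[
 g=\sum_i(\lambda_i-\nu_i)(Q(t_i)),
\]
where $\nu_i$ is a weight of $V_{\lambda_i}$. The difference
$\lambda_i-\nu_i$ is a sum of roots $\alpha$ with
$\langle\lambda_i,\alpha^\vee\rangle>0$. Such a root is positive on the arc,
so $\re\alpha(Q)$ is a negative power of $s$ times a positive analytic
function of $s^{1/m}$. Thus $g$ is growing unless $\nu_i=\lambda_i$ for all
$i$.

By Lemma~\ref{LmPoincare}, $\Psi$ is recessive if and only if $y$ is moderate
on all of $R$. This proves (a), except for the fusion of inner points. It
also proves (b), since keeping the outermost end fixed and contracting the
others gives a path in $R$ on which $\rho\ge\mathrm{const}\cdot\tau$.

\emph{Step 2.} Consider the fusion of two ends or of two inner points. In
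the second case include their distance among the coordinates of $R$ and in
the minimum defining $\rho$. Contract the ends by $\tau$, and put the two
points at a distance of order $\tau^K$, with $K$ large. There $y$ is
polynomially bounded by Step~1.

Let $u$ be the difference of the two points. The function
$\Phi=u^{\hbar\Omega}\Psi$ satisfies an equation $\partial_u\Phi=\Theta\Phi$.
Since $\hbar$ is nilpotent,
$\|\Theta\|\le\mathrm{const}\cdot\tau^{-K_0}\bigl|\log|u|\bigr|^{K_0}$ with
$K_0$ independent of $K$. For large $K$ the integral of $\|\Theta\|$ over the
remaining segment is bounded, and so is the variation of $Q$. Hence the
limit~\eqref{fusion} satisfies the recessive estimate, with the weight
$\lambda+\mu$ at the fused point in the case of ends.

In that case write $V_\lambda\otimes V_\mu=V_{\lambda+\mu}\oplus V'$. The
weight $\lambda+\mu$ does not occur in $V'$. So all exponents for the
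component in $V'$ are growing, and this component vanishes by
Lemma~\ref{LmPoincare}. In both cases fusion is injective, and by Step~1 the
two spaces of recessive sections have equal dimensions. This proves (a) and
(c).

\emph{Step 3.} A root with $\langle\lambda,\alpha^\vee\rangle>0$ is positive
on $a$ and on $a'$, so it has no Stokes curve between them. Inserting
regular rays, we may assume that $a$ and $a'$ lie in a sector on
which~\eqref{HT} and~\eqref{factor} hold. Add to $R$ a coordinate
$c\in[0,1]$, and put the moving end on the arc
$\theta=(1-c)\theta_a+c\theta_{a'}$. Include in $\rho$ the differences between
its radius and the other radii on $a$ and $a'$.

The function $s^{-p}(\theta-\theta_\alpha)$ is a convex combination of its
values on $a$ and $a'$. These have the same sign, and each is a negative
power of $s$ times a non-vanishing analytic function. Moreover,
$s\partial_s\log|u|\to0$ uniformly in $c$ for the factor $u$
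in~\eqref{factor}. So $\alpha(Q)$ is growing on the new region, and (d)
follows from Lemma~\ref{LmPoincare}.
\end{proof}

\subsection{Constructing the map $\RH_\nabla$}\label{CONSTR}
Fix $N$ and $n$. Let $F_\bmu$ be the space of recessive sections with no inner
points and with one end on each arc $a$, labelled $V_{\mu_a}$. Thus
$F_0=\FF_{N,n}$. For $\Gamma\in S_\bl$ define
\[
 W_\Gamma:F_{\bl+\bmu}\to F_\bmu
\]
as follows. Split each end by Proposition~\ref{PrRec}(c), move the points
$V_{\lambda_a}$ into $\Sigma$ by (b), and apply $\Gamma$ by (a). All three
operations are restrictions of the functor of Proposition~\ref{PrSkein}.
Hence the definition of the product in $S$ and coassociativity give
\[
 W_{\Gamma'}W_\Gamma=W_{\Gamma'\Gamma}.
\]
By (d), replacing an arc by a regular arc not separated from it by a Stokes
curve does not change these maps.

An incidence web acts by zero. Indeed, split off its two copies of
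$V_\lambda$ while they are still ends. By (d) we can bring them to the same
arc, keeping the section recessive. By (c) their fusion lies in
$V_{2\lambda}$, which the web kills.

On the associated graded spaces $W_\Gamma$ is multiplication by the value at
$\xi$ of the section $\Gamma\bmod\hbar$. In particular, all the maps
$W_f:F_{\mathbf d+\bmu}\to F_\bmu$ are invertible. Now
$\bigoplus_\bmu F_\bmu^*$ is a graded right $S$-module killed by a power of
$\hbar$, and its localization at $f$ has degree zero part $F_0^*$. We obtain
a left action of $\bS$ (for a coarse system) or of $\Oh$ (for a fine one) on
$\FF_{N,n}$, given by
\begin{equation}\label{RH}
 \Gamma f^{-j}\mapsto W_\Gamma\,(W_{f^j})^{-1}.
\end{equation}
The actions are compatible with $\bS\to\Oh$. An element $\varphi$ acts on
$\gr\FF_{N,n}$ by the scalar $\varphi(\xi)$. So the $n$-th power of the
maximal ideal of $\xi$ acts by zero, and the action extends to the
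completion at $\xi$.

The horizontal maps of Lemma~\ref{LmKZB} are algebraic on $(X^\circ)^l$,
natural in the labels, and compatible with restriction to diagonals. So they
preserve recessive sections and commute with~\eqref{RH}. The same holds for
the projections lowering $N$ and $n$. In the limit we get a homomorphism
$\RH_\nabla$ to $\End_U(\FF_\nabla)^{\Aut(\nabla)}$, natural under gauge
transformations.

Modulo $\hbar$, the connection~\eqref{kzb} is induced by the universal
deformation of $\nabla$ over the Artinian ring $\FF_{N,n}/\hbar\FF_{N,n}$.
Its recessive sections are the lines of its flags. Hence
$\RH_\nabla(\varphi)\vac$ reduces to the pullback of $\varphi$. This proves
Theorem~\ref{ThRH}(a) for $Q$ in general position.

\subsection{Proof of Theorem~\ref{ThRH}(b) in general position}\label{ISO}
We use the following standard fact. Let $P$ and $E$ be $\hbar$-adically
separated $\C[[\hbar]]$-modules, with $P$ complete and $E$ torsion-free. A
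map $P\to E$ that is injective (resp.\ bijective) modulo $\hbar$ is injective
(resp.\ bijective).

Let $E\subset\FF_\nabla$ consist of the $\Aut(\nabla)$-invariant vectors $v$
with $v\tilde\fg_\out=0$. Since $\vac$ generates $\FF_\nabla$ topologically,
the second of the maps
\[
 \widehat{\mathcal O}_{\hbar,\xi}\longrightarrow
 \End_U(\FF_\nabla)^{\Aut(\nabla)}\xrightarrow{\ W\mapsto W\vac\ }E
\]
is injective. Since $\FF_\nabla$ is torsion-free, $E/\hbar E$ embeds in
$\FF_\nabla/\hbar\FF_\nabla$.

For $u\in U$ and $x\in\fg_\out$ we have
$\vac u\tilde x=-\vac[\tilde x,u]$. By~\eqref{rel}, the derivation
$\hbar^{-1}[\tilde x,\cdot\,]$ reduces to the infinitesimal gauge
transformation $A\mapsto dx+[A,x]$. So $E/\hbar E$ consists of formal
functions invariant under $\fg_\out$ and $\Aut(\nabla)$. By
Lemma~\ref{LmClassical} and part (a), the composition above is bijective
modulo $\hbar$. So it is bijective, and both maps are isomorphisms.

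Now let $\nabla$ run over the connections with the given irregular types. By
Lemma~\ref{LmClassical} the map
\begin{equation}\label{joint}
 \Oh\to\prod_\nabla\FF_\nabla,\qquad
 \varphi\mapsto\bigl(\RH_\nabla(\varphi)\vac\bigr)_\nabla
\end{equation}
is injective modulo $\hbar$. Hence it is injective and $\Oh$ is torsion-free.
This proves Proposition~\ref{PrBetti}(a).

\subsection{Horizontality}
\begin{lemma}\label{LmHor}
Consider an admissible family near a point $b_0$, and a coarse system for
$Q_{b_0}$.

{\rm(a)} For $\varphi\in\bS$ the family $\RH_{\nabla_b}(\varphi)$ is
holomorphic and horizontal.

{\rm(b)} A horizontal family that vanishes at a point vanishes near this
point.
\end{lemma}
\begin{proof}
(a) The vector field $\tilde\partial$ moves framed configurations. So it acts
as a Lie derivative $\FF_{N',n+1}(\mathbf V)\to\FF_{N,n}(\mathbf V)$. Over
the dual numbers, $1+\varepsilon\tilde\partial$ is an automorphism of the
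family of affine curves, and it takes~\eqref{kzb} to the same formula for
another kernel and other coordinates. By Lemma~\ref{LmKZB},
$\tilde\partial$ therefore commutes with the connection along the fibers.
For the same reason it commutes with~\eqref{fusion}, hence with the action
of webs.

It remains to see that $\tilde\partial$ preserves recessive sections. The
rays are fixed and the pole orders of the $\alpha(Q_b)$ are constant. So the
estimates of Step~1 in the proof of Proposition~\ref{PrRec} are locally
uniform in $b$. By Lemma~\ref{LmPoincare} the spaces $F_\bmu$ form
holomorphic vector bundles on $B$. For a holomorphic section $\Psi$ of such a
bundle, $e^{\sum\mu_a(Q_b(t_a))}\Psi$ has a locally uniform polynomial bound.

By Cauchy's inequality, the derivatives of $\Psi$ in $b$ satisfy the
recessive estimate. So do the derivatives in the points and in the framings,
by~\eqref{kzb}. The coefficients of $\tilde\partial$ are meromorphic, so
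$\tilde\partial\Psi$ is recessive. Thus $\tilde\partial$ commutes with all
$W_\Gamma$, and hence with~\eqref{RH}.

(b) The equation $\tilde\partial(W\vac)=0$ expresses the derivative of each
component of $W\vac$ as a linear combination of finitely many components,
with holomorphic coefficients. By induction all components vanish to every
order at the point. They are holomorphic, so they vanish on any connected
neighborhood.
\end{proof}

\subsection{End of the proofs}
Let $B$ be a small connected open set of admissible deformations of
$(X,D,Q)$ over which the algebras $\bS$, $\bS'$ of two coarse systems are
defined. Suppose $\varphi\in\bS$ and $\varphi'\in\bS'$ have the same image in
$\Oh$ at one point of $B$ in general position. Fix $\xi\in Z$, and let
$\nabla_b$ be the connection with Stokes data $\xi$. Locally these
connections form isomonodromic families. By Lemma~\ref{LmHor}, the set of $b$
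with
\[
 \RH_{\nabla_b}(\varphi)=\RH_{\nabla_b}(\varphi')
\]
is open and closed, so it is all of $B$. Since $\xi$ is arbitrary
and~\eqref{joint} is injective, $\varphi$ and $\varphi'$ have the same image
at every point in general position.

Taking $\varphi'=0$, we see that the kernel of $\bS\to\Oh$ does not depend on
the point. The general case shows that the quotients by these kernels glue
to a local system. It is unique by Lemma~\ref{LmArcs}(b). This proves
Proposition~\ref{PrBetti}(b).

We also see that $\RH_{\nabla_b}$ kills the kernel for \emph{every} $b\in B$.
This proves Theorem~\ref{ThRH}(a) for arbitrary irregular types. The argument
of~\S\ref{ISO} now applies without change and proves Theorem~\ref{ThRH}(b).

Locally constant sections of $\Oh$ lift locally to $\bS$, so
Theorem~\ref{ThMon}(a) follows from Lemma~\ref{LmHor}(a). In an isomonodromic
family $\xi$ is constant, and the $n$-th power of its maximal ideal kills
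$\FF_{N,n}$ for all $b$. Hence $\RH_{\nabla_b}(\varphi)$ is holomorphic and
horizontal for every $\varphi\in\widehat{\mathcal O}_{\hbar,\xi}$. By
Theorem~\ref{ThRH}(b) these families pass through every invariant
endomorphism. By Lemma~\ref{LmHor}(b) they are its only horizontal
continuations. This proves Theorem~\ref{ThMon}(b). \qed

\end{document}
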